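\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\sS}{\mathsf S}
\newcommand{\Av}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Stability of the absolutely continuous spectrum]{The absolutely continuous spectrum of selfadjoint and dissipative Schr\"odinger operators:\\ Necessity of the trace class condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

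\begin{document}

\begin{abstract}
We determine exactly which pointwise bounds on a perturbation preserve the absolutely continuous spectrum of every Schr\"odinger operator with bounded potential in dimension $d\geq2$. For both selfadjoint and dissipative perturbations, it is necessary and sufficient that the bound be integrable. The same condition governs the existence of wave operators.

In particular, a perturbation of size $O(|x|^{-d})$ can remove the absolutely continuous spectrum from a whole interval. This proves, with the optimal exponent, Yafaev's conjecture that short-range scattering theory fails over general bounded backgrounds. The examples are networks of waveguides which lead a single wave through the perturbation once in every available transverse mode.
\end{abstract}
\maketitle

\section{Introduction}

Whether waves continue to escape to infinity when a medium is slightly changed, or made slightly absorbing, is one of the first questions of scattering theory. In spectral terms it concerns the stability of the absolutely continuous (a.c.) spectrum. For an absorbing medium the Hamiltonian is dissipative, and this spectrum is described by the functional model of Sz.-Nagy and Foias \cite{SFBK}, in the form developed by Pavlov \cite{Pav} and Naboko \cite{Nab}. Brown, Marletta, Naboko and Wood \cite{BMNW} have expressed the selfadjoint dilation and the characteristic function of a general maximal dissipative operator through its parameters. Their stated aim is to obtain spectral results directly in terms of coefficients, and their main example is the Schr\"odinger operator with a bounded complex potential.

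Let $L=-\Delta+q$ in $L^2(\R^d)$ with $q$ real and bounded, and let $W$ be a real perturbation satisfying $|W(x)|\leq C(1+|x|)^{-\rho}$. There are two classical methods of comparing $L+W$ with $L$. The smooth method needs only $\rho>1$, but it requires detailed knowledge of $L$, as is available for $q=0$. The trace class method of Kato and Birman works for every $q$, but needs $W\in L^1$, that is, $\rho>d$; see \cite{RS,Ya92}, and \cite{Dav,Nei} for dissipative versions. Yafaev \cite{Ya00,Ya04} asked whether for $d>1$ the wave operators exist for every bounded $q$ as soon as $\rho>1$. He conjectured that they do not, and that even the a.c.\ spectrum is unstable.

In one dimension the two thresholds coincide and more is known. Romanov \cite{Rom} proved that a bounded, non-negative, non-integrable imaginary part of the potential destroys the a.c.\ spectrum on the half-line. Real perturbations behave better. For $q=0$ the condition $W\in L^2$ suffices, by a theorem of Deift and Killip \cite{DK}, and Kiselev, Last and Simon \cite{KLS} conjectured the same for general backgrounds. In the abstract setting the trace class is optimal by the Weyl-von Neumann-Kuroda theorem \cite{Kur}, but the perturbations provided by that theorem are not potentials.

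We show here that in every dimension $d\geq2$ the trace class condition cannot be weakened at all. Given any bounded function $V\geq0$ which is not integrable, and any compact interval $I$, we construct a smooth bounded $q$ and a function $0\leq W\leq V$ such that the a.c.\ spectrum of $L$ fills $I$, while $L+W$ and $L+iW$ have none there (Theorem \ref{thm:main}). Integrability of $V$ is therefore equivalent to the existence of wave operators, and to the stability of the a.c.\ spectrum under selfadjoint or dissipative perturbations bounded by $V$, over all bounded backgrounds (Theorem \ref{thm:crit}). Yafaev's conjecture follows for the entire range $1<\rho\leq d$. We are not aware of an earlier proof of it.

The mechanism is the following. A wide straight waveguide which covers a piece of $W$ has a large number $N$ of transverse modes. Far from this piece we separate the modes and connect them in series, so that one wave crosses $W$ a total of $N$ times. Its phase then changes by an amount comparable to the \emph{volume} integral of $W$, rather than to a line integral. An interferometer converts this change of phase into reflection, and infinitely many interferometers stop the wave.

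Several ingredients are familiar. Multipass cells and Mach-Zehnder interferometers are standard devices in optics. Slowly varying waveguides are treated by the adiabatic approximation \cite{BF}; see \cite{EK} for waveguides in general. Sparse sequences of scatterers were used to produce singular spectrum by Pearson \cite{Pea} and by Simon and Spencer \cite{SS}, and averaging over the phases between scatterers also appears in \cite{ATAF}. Bellissard and Schulz-Baldes \cite{BSB} showed that a.c.\ spectrum is compatible with very slow transport in higher dimensions.

Section 2 recalls how the dilation and the characteristic function describe the a.c.\ spectrum, and contains the sufficiency of the trace class condition. Section 3 deals with straight waveguides. In Section 4 we construct the components of our networks, and in Section 5 we combine them into an interferometer. The potentials are defined in Section 6 and the main theorems are proved in Section 7. Section 8 compares the results with the existing theory.

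\section{Basic properties of the absolutely continuous spectrum}

Let $L=-\Delta+q$ be as above, with domain $H^2(\R^d)$, and let $A=L+U$, where $U$ is a bounded function with $\Im U\geq0$. Then $A$ is maximal dissipative. It has a selfadjoint dilation $\cL$ in a larger Hilbert space, so that
\begin{equation}\label{dil}
(A^*-z)^{-1}=P_{L^2}(\cL-z)^{-1}|_{L^2},\qquad \Im z>0;
\end{equation}
see \cite{SFBK} or \cite[Theorem 7.4]{BMNW}. Throughout this section $z=E+i\eta$ with $E$ real and $\eta\downarrow0$.

\begin{definition}
For $f\in L^2(\R^d)$ put
$$F_f(E)=\limsup_{\eta\downarrow0}\ \eta\norm{(A^*-z)^{-1}f}^2 .$$
We denote by $\Sigma(A)$ the smallest set, modulo Lebesgue null sets, outside which each $F_f$ vanishes almost everywhere.
\end{definition}

All relations between such sets are understood modulo null sets. By \eqref{dil}, $\eta\|(A^*-z)^{-1}f\|^2$ is at most $\pi$ times the Poisson integral of the spectral measure of $f$ for $\cL$. Hence $\int F_f\,dE\leq\pi\norm f^2$. As $F_f^{1/2}$ is subadditive in $f$, the set $\Sigma(A)$ is determined by any dense set of vectors $f$. For selfadjoint $A$ it is the essential support of the a.c.\ spectrum.

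\begin{remark}\label{rem:char}
Put $\Gamma=\sqrt{2\Im U}$. The characteristic function of $A$ is $S(z)=1+i\Gamma(A^*-z)^{-1}\Gamma$, and by \cite[Lemma 4.1]{BMNW}
$$\norm f^2-\norm{S(z)f}^2=2\eta\norm{(A^*-z)^{-1}\Gamma f}^2 .$$
So $S(E+i0)$ is isometric for a.e.\ $E\notin\Sigma(A)$. Being equal to its transpose, it is then unitary. Thus $A$ has no a.c.\ spectrum outside $\Sigma(A)$ in the sense of the functional model.
\end{remark}

We use the following theorem of Birman and Entina \cite{BE}, \cite[Section 6.1]{Ya92}. If $\cL$ is selfadjoint, $K$ is Hilbert-Schmidt and $f$ is a vector, then $K(\cL-z)^{-1}f$ converges in norm for a.e.\ $E$.

\begin{lemma}\label{lem:bv}
Let $\omega\geq0$ be bounded and integrable on $\R^d$.
\begin{enumerate}
\item For each $f\in L^2$, the vector $\omega^{1/2}(A^*-z)^{-1}f$ converges in $L^2$ for a.e.\ $E$.
\item $\eta^{1/2}\norm{(A^*-z)^{-1}\omega^{1/2}}\to0$ for a.e.\ $E\notin\Sigma(A)$.
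\end{enumerate}
\end{lemma}

\begin{proof}
By the Trotter formula, the kernel of $e^{-tA^*}$ is dominated by that of $e^{Ct}e^{t\Delta}$. Hence, for $m=d$ and large negative $\zeta$, the operators $K=\omega^{1/2}(A^*-\zeta)^{-m}$ and $K'=(A^*-\zeta)^{-m}\omega^{1/2}$ are Hilbert-Schmidt. We have
$$(A^*-z)^{-1}=\sum_{l=1}^m(z-\zeta)^{l-1}(A^*-\zeta)^{-l}+(z-\zeta)^m(A^*-\zeta)^{-m}(A^*-z)^{-1}.$$
So (1) follows from \eqref{dil} and the Birman-Entina theorem.

For (2), let $(f_j)$ be the image of an orthonormal basis under $K'$. It suffices to show that $\sum_j\eta\|(A^*-z)^{-1}f_j\|^2\to0$. Each term tends to zero for a.e.\ $E\notin\Sigma(A)$. By \eqref{dil}, the upper limit of the sum over $j>J$ has integral at most $\pi\sum_{j>J}\norm{f_j}^2$, which tends to zero as $J\to\infty$.
\end{proof}

The next result belongs to the trace class theory. We include its short proof.

\begin{proposition}\label{prop:trace}
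If $U\in L^1(\R^d)$, then $\Sigma(A)=\Sigma(L)$. If in addition $U$ is real, then the wave operators for the pair $(A,L)$ exist and are complete.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:bv} with $\omega=|U|$ to the identity
$$(A^*-z)^{-1}f=(L-z)^{-1}f-(L-z)^{-1}\overline U(A^*-z)^{-1}f .$$
This gives $\Sigma(A)\subseteq\Sigma(L)$, and exchanging the two operators gives the reverse inclusion. For real $U$ and any bounded interval $J$, the operator $1_J(A)U1_J(L)$ is a product of two Hilbert-Schmidt operators. Since $A$ and $L$ have the same domain, Birman's theorem \cite[Theorem XI.10]{RS} gives the second statement.
\end{proof}

\section{Waveguides and their modes}

From now on $d\geq2$. Along a directed line in $\R^d$ we use Cartesian coordinates $(s,y)\in\R\times\R^{d-1}$. We fix a smooth function $\chi$ which vanishes on $(-\infty,0]$, is strictly increasing on $[0,1]$ and equals $1$ on $[1,\infty)$.

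Fix a smooth radial function $v\leq0$, supported in $\{|y|<1\}$, such that $h=-\Delta_y+v$ has a negative ground state energy $\lambda_\circ$. Let $\phi>0$ be the normalised ground state, and let $\lambda_*\leq0$ be the bottom of the rest of the spectrum of $h$. Fix a compact interval $I\subset(\lambda_\circ,\lambda_*)$. The energy $E$ ranges over $I$, the coupling constant $\kappa$ ranges over $\{0,1,-i\}$, and
$$k=\sqrt{E-\lambda_\circ},\qquad e^\pm=k^{-1/2}e^{\pm iks}\phi(y).$$
In this section the positive constants $c,C$ depend only on $d,v,I$ and $\chi$.

We shall use an elementary decay estimate, which follows by considering spherical means. If $\Psi\geq0$ and $\Delta\Psi\geq 2|\max I|\,\Psi$ in a ball $B(x,t)$ with $t\geq1$, then
\begin{equation}\label{decay}
\Psi(x)\leq Ce^{-ct}\int_{B(x,t)}\Psi .
\end{equation}
It applies to any sum of squared moduli of solutions of $-\Delta u=\lambda u$ with $\lambda\leq\max I$.

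\begin{definition}
A real function $p\in C_c^\infty(\R^{d-1})$ is admissible if $I$ does not meet the spectrum of $h_p=-\Delta_y+p$. A basis of modes is a real orthonormal basis of eigenfunctions $\phi_j$ of $h_p$ for the eigenvalues $\lambda_j$ below $I$. We put
$$k_j=\sqrt{E-\lambda_j},\qquad e_j^\pm=k_j^{-1/2}e^{\pm ik_js}\phi_j(y),\qquad \Pi(y)=\sum_j\phi_j(y)^2,$$
and write $P$ for the projection onto the span of the modes.
\end{definition}

It is essential that the estimates in the next two lemmas do not depend on $N$.

\begin{lemma}\label{lem:array}
There are $D_0>2$ and $\delta_0>0$ with the following property. Let the points $y_1,\dots,y_N$ have mutual distances at least $D_0$, and let $0\leq\delta_j\leq\delta_0$. Then
\begin{equation}\label{array}
p=\sum_{j=1}^N(1+\delta_j)\,v(\cdot-y_j)
\end{equation}
is admissible with exactly $N$ modes, and $\dist(I,\sigma(h_p))\geq c$. Moreover, $\Pi\leq C$ everywhere and $\Pi\geq c$ on each ball $B(y_j,1)$.
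\end{lemma}

\begin{proof}
Here $o(1)$ refers to $D_0\to\infty$, $\delta_0\to0$, and is uniform in $N$. Take a smooth partition $\sum_{j=0}^N\vartheta_j^2=1$ with gradients $O(1/D_0)$, where for $j\geq1$ the function $\vartheta_j$ equals $1$ on $B(y_j,D_0/4)$ and is supported in $B(y_j,D_0/2)$. Put $f_j=\phi(\cdot-y_j)$. The IMS localisation formula gives
$$h_p\geq\lambda_*-o(1)-(\lambda_*-\lambda_\circ)\sum_{j=1}^N\ip{\cdot}{\vartheta_jf_j}\vartheta_jf_j .$$
Combined with the disjointly supported trial functions $\vartheta_jf_j$, this shows that $h_p$ has $N$ eigenvalues equal to $\lambda_\circ+o(1)$ and no other spectrum below $\lambda_*-o(1)$.

Next, $\Pi(y)$ is the maximum of $|f(y)|^2$ over unit vectors $f$ in the range of $P$. Each derivative of $p$ is bounded independently of $N$, so elliptic regularity gives $\Pi\leq C$. Likewise
$$(1-P)f_j=(h_p-\lambda_\circ)^{-1}(1-P)(h_p-\lambda_\circ)f_j$$
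is $o(1)$ in every Sobolev norm. Hence $\Pi^{1/2}\geq|Pf_j|\geq f_j-o(1)$, which gives the lower bound.
\end{proof}

We call \eqref{array} an \emph{array} of $N$ wells. For an array, the outgoing Green operator of the straight waveguide $H_p=-\partial_s^2+h_p$ is
$$G=G'+(H_p-E)^{-1}(1-P),\qquad G'(x,x')=\sum_j\frac{i}{2k_j}e^{ik_j|s-s'|}\phi_j(y)\phi_j(y').$$
By Lemma \ref{lem:array}, the kernel $G'$ and the norm of the second term are bounded by $C$.

Let $\theta>0$ be a small constant, depending only on $d,v$ and $I$. It is fixed by the proofs of Lemmas \ref{lem:load} and \ref{lem:phase}. A \emph{load} for the array is a function $W\geq0$ which vanishes outside a bounded subset of $\R\times\bigcup_jB(y_j,1)$ and satisfies
$$\norm W_1=\theta,\qquad\norm W_\infty\leq\theta .$$
For a load, the operator $K_0=W^{1/2}GW^{1/2}$ satisfies
\begin{equation}\label{K0}
\norm{K_0}\leq C\theta .
\end{equation}

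\begin{lemma}\label{lem:load}
Let $W$ be a load. For any incoming amplitudes $a=(a_j^\pm)\in\C^{2N}$, the equation
\begin{equation}\label{LS}
\psi=\sum_{j,\pm}a_j^\pm e_j^\pm-\kappa GW\psi
\end{equation}
has a unique solution, and $(H_p+\kappa W-E)\psi=0$. For large $\pm s$ we have $\psi=\sum_j(b_j^\pm e_j^\pm+a_j^\mp e_j^\mp)$ up to an exponentially decaying remainder, where
\begin{equation}\label{out}
b_j^\pm=a_j^\pm-\frac{i\kappa}2\ip{W\psi}{e_j^\pm}.
\end{equation}
The map $a\mapsto b$ is a contraction, and its matrix is symmetric when amplitudes are labelled by the mode and the end of the guide. Finally, let $\Psi$ be the sum of $|\psi|^2$ over the $2N$ coordinate vectors $a$. Then
\begin{equation}\label{Psi}
\Psi(s,y)\leq Ce^{-ct}\quad\hbox{ whenever }\quad t=\min_j|y-y_j|\geq2 .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{LS} by $W^{1/2}$ reduces it to the inversion of $1+\kappa K_0$, and $\norm{K_0}\leq1/8$ for small $\theta$. The term $G'$ gives \eqref{out}. The other term of $G$ equals $(H_p+MP-E)^{-1}(1-P)$ for large $M$. Since the modes decay exponentially, so does its contribution, by the Combes-Thomas argument. Green's formula gives $|b|^2-|a|^2=\Im\kappa\int W|\psi|^2\leq0$, and its bilinear version gives the symmetry.

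We have $\sum_{j,\pm}\|W^{1/2}e_j^\pm\|^2\leq C\theta$, and $\|1_QGW^{1/2}\|\leq C$ for each unit cube $Q$. Together with $\Pi\leq C$, this gives $\int_Q\Psi\leq C$. Now \eqref{Psi} follows from \eqref{decay}.
\end{proof}

We conclude this section by showing that the flux through a long isolated guide is carried by its mode. For $R>0$ put
\begin{equation}\label{amp}
\sigma^\pm=[-\partial_s^2,\chi(s-R)]e^\pm,\qquad a(w)=\frac1{2i}\int w\sigma^-,\qquad b(w)=-\frac1{2i}\int w\sigma^+ .
\end{equation}
Integration by parts shows that $a(w)=a$ and $b(w)=b$ for $w=ae^++be^-$.

\begin{lemma}\label{lem:flux}
For large $R$ there is a cut-off function $0\leq\vartheta\leq1$, equal to $1$ for $|x|\leq R$ and supported in $|x|<2R$, with the following property. If $(-\Delta+1_{s>0}v(y)-E)w=0$ in the shell $\Omega=\{R/2<|x|<3R\}$, then
$$\Big|\,\Im\int\overline w\,\nabla w\cdot\nabla\vartheta+|a(w)|^2-|b(w)|^2\Big|\leq Ce^{-cR}\norm w_{L^2(\Omega)}^2 .$$
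\end{lemma}

\begin{proof}
Let $\norm w_{L^2(\Omega)}=1$. Take $\vartheta=(1-\chi(s-R))\vartheta_0$, where $\vartheta_0$ has bounded gradient, equals $1$ for $|x|\leq3R/2$ and is supported in $|x|<2R$. By \eqref{decay} and interior estimates, $w$ and $\nabla w$ are $O(e^{-cR})$ at distance at least $R/20$ from $\partial\Omega$ and from the half-line $\{s>0,\ y=0\}$.

Cut $w$ off in the variable $y$ at $|y|\approx R/10$. The result solves $(-\partial_s^2+h-E)\widetilde w=O(e^{-cR})$ for $|s-R|\leq R/4$. On the orthogonal complement of $\phi$ we have $h-E\geq c$, so the corresponding component of $\widetilde w$ is $O(e^{-cR})$ in $H^1$ for $|s-R|\leq2$. The component along $\phi$ solves an ordinary differential equation and equals $a(w)e^++b(w)e^-+O(e^{-cR})$ there. The flux of $ae^++be^-$ through a cross-section is $|a|^2-|b|^2$, proving the result.
\end{proof}

\section{Components and their scattering matrices}

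We work with approximate solutions. For a finite family $g=(g_l)$ of functions depending on $E$ and $\kappa$, define a function $\rho$ on the cubes $Q$ of the unit lattice, and the \emph{size} $[g]$, by
$$\rho|_Q=\sup_{E,\kappa}\Big(\sum_l\norm{g_l}_{L^2(Q)}^2\Big)^{1/2},\qquad[g]=\int\rho .$$
With the convention $0/0=0$, we then have
\begin{equation}\label{rho}
\norm\rho_\infty\leq\norm\rho_1=[g],\qquad\sum_l\int\frac{|g_l|^2}\rho\leq[g].
\end{equation}

We regard $x_d$ as height and write $\cP$ for the $(x_1,x_d)$-plane. A \emph{lead} is a half-line in $\cP$, directed towards infinity, which carries the potential $v(y)$.

\begin{definition}
A component consists of the following data.
\begin{enumerate}
\item A smooth real potential $q$, which outside a compact set consists of $m$ leads with distinct directions, and a bounded compactly supported function $W\geq0$.
\item A symmetric contractive $m\times m$ matrix $\sS(E,\kappa)$, the scattering matrix.
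\item Waves, depending linearly on $a\in\C^m$, of the form
$$u_a=\sum_{l=1}^m\chi(s)\big(a_le^-+(\sS a)_le^+\big)+u_a' .$$
The $l$th term is written in the coordinates of the $l$th lead. The remainder $u_a'$ decays exponentially in the $H^2$ sense, uniformly in $E$.
\end{enumerate}
The data are continuous in $E$. The error of the component is the size of the family of residuals $(-\Delta+q+\kappa W-E)u_a$, where $a$ runs through the coordinate vectors.
\end{definition}

Two waves in a straight guide are glued by means of $\chi$ and $1-\chi$. This creates no residual if they agree, and a small one if they nearly agree. Where $W=0$, complex conjugation reverses a wave, so transmission factors are the same in both directions. All potentials constructed below are bounded by one constant.

The first lemma allows us to change the cross-section of a guide.

\begin{lemma}\label{lem:taper}
Let $p_t$, $0\leq t\leq1$, be a path of admissible functions, continuous in $L^\infty$, with supports in a fixed compact set $Y$. There are bases of modes for $p_0$ and $p_1$ with the following property. One can find a smooth potential, supported in $\R\times Y$, equal to $p_0$ for $s\leq0$ and to $p_1$ for large $s$, and waves $u_j$ with residuals of arbitrarily small size, such that $u_j=e_j^+$ for $s\leq0$ and $u_j=\tau_j(E)e_j^+$ for large $s$, where $|\tau_j|=1$.
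\end{lemma}

\begin{proof}
Replacing the path by a Bernstein polynomial of high degree, we may assume that it is polynomial in $t$. By analytic perturbation theory \cite[Chapters II and VII]{Kato}, there are analytic eigenvalues $\lambda_j$ and real analytic modes $\phi_j$, with $\ip{\phi_j'}{\phi_l}=0$ whenever $\lambda_j\equiv\lambda_l$. Distinct eigenvalue branches meet at only finitely many points. We reparametrise by $\chi$, so that the path is smooth on $\R$ and constant outside $[0,1]$.

Use the potential $p_{\eps s}(y)$ and put $\Theta(s)=\int_0^sk_j(\eps s')\,ds'$. For a function $f(t,y)$, evaluated at $t=\eps s$, we have
$$e^{-i\Theta}(-\Delta+p_{\eps s}-E)e^{i\Theta}f=(h_{p_t}-\lambda_j)f-i\eps(2k_jf'+k_j'f)-\eps^2f'',$$
where primes denote derivatives in $t$. Let $0\leq\beta\leq1$ belong to $C_c^\infty(0,1)$, vanish near the meeting points, and equal $1$ on $[0,1]$ outside finitely many intervals of total length $\delta$. Take
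$$u_j=e^{i\Theta}f,\qquad f=k_j^{-1/2}\phi_j+2i\eps\beta k_j^{1/2}(h_{p_t}-\lambda_j)^{-1}\phi_j' .$$
The last term is well defined, because $\phi_j'$ is orthogonal to the kernel of $h_{p_t}-\lambda_j$ on the support of $\beta$. All these functions and their derivatives decay exponentially in $y$. The residual is supported in $0\leq s\leq1/\eps$ and equals $-2i\eps(1-\beta)k_j^{1/2}e^{i\Theta}\phi_j'+O_\delta(\eps^2)$. Its size is therefore $O(\delta)+O_\delta(\eps)$. We choose first $\delta$ and then $\eps$.
\end{proof}

\begin{lemma}\label{lem:bend}
The following components, with $W=0$, exist with arbitrarily small error.
\begin{enumerate}
\item A bend through any given angle $\alpha\in(-\pi,\pi)$. It has two leads, no reflection and a unimodular transmission coefficient.
\item A wall. It has one lead and a unimodular reflection coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a curve in $\cP$ with curvature $\eps\beta(\eps s)$, where $\beta=\alpha\chi'$ and $s$ is arc length. Normal coordinates $(s,y)$ are valid for $|y|\leq\gamma(\eps^{-1}+|s|)$, with a small $\gamma$ independent of $\eps$. Use the potential $v(y)$, and let $\nu$ be the component of $y$ in $\cP$. The metric factor is $1-\eps\beta\nu$. Hence, for $f=f(\eps s,y)$,
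$$e^{-iks}(-\Delta+v-E)e^{iks}f=(h-\lambda_\circ)f+\eps\beta(2k^2\nu+\partial_\nu)f-2i\eps kf'+O(\eps^2).$$
The function $(2k^2\nu+\partial_\nu)\phi$ is odd in $\nu$ and so orthogonal to $\phi$. We may therefore take
$$k^{1/2}f=\phi-\eps\beta\,(h-\lambda_\circ)^{-1}(2k^2\nu+\partial_\nu)\phi .$$
The residual is $O(\eps^2e^{-c|y|})$ on a piece of length $1/\eps$. Cutting the wave off within the coordinate neighbourhood adds an exponentially small error.

(2) For $M>\max_Ik^2$, the equation $-f''+M\chi f=k^2f$ has a real solution which decays as $s\to+\infty$. Then $f(s)\phi(y)$ is an exact, totally reflected wave for the potential $v(y)+M\chi(s)$. Cut off this potential smoothly at a large distance from the origin, keeping only the lead $s<0$. The error is exponentially small in that distance.
\end{proof}

Next we separate the modes of an array. The guide is parallel to the $x_1$-axis, so that $y=(x_2,\dots,x_d)$.

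\begin{lemma}\label{lem:fan}
Let $p$ be an array of $N$ wells with centres at height at least $T$. The guide $p(y)$, $x_1\leq0$, can be continued within $\{x_d\geq T-1\}$ to a potential ending in $N$ leads, the $j$th of which makes the angle $j\pi/(4N)$ with the $x_1$-axis. This can be done so that, for a suitable basis of modes, $e_j^+$ continues to a unimodular multiple of $e^+$ on the $j$th lead, with residuals of arbitrarily small size.
\end{lemma}

\begin{proof}
The order of the choices matters. First fix distinct $\delta_j\in[0,\delta_0]$. For each $j$, Lemmas \ref{lem:taper} and \ref{lem:bend} give a single guide with small error which changes the cross-section from $(1+\delta_j)v$ to $v$ and then bends upwards through $j\pi/(4N)$.

Second, place these guides in $\cP$, starting side by side at heights $T+jD$. Their distances from each other are at least a constant multiple of $D$, and grow linearly along the leads. So the residual which the wave in one guide acquires from the others has size $o(1)$ as $D\to\infty$. Their initial cross-sections form an array $p_1$. The ground state energies of its wells are distinct. Hence, as $D\to\infty$, the eigenvalues and modes of $p_1$ approach those of the individual wells, with uniform exponential decay by \eqref{decay}. Gluing the exact waves of $p_1$ to the waves in the single guides therefore also costs $o(1)$. Fix a large $D$.

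Finally, $p$ and $p_1$ are joined by a path of arrays with centres at height at least $T$. Indeed, the unordered configurations of $N$ points in a half-space or half-line form a path-connected set, and a dilation makes all distances along the path at least $D_0$. Apply Lemma \ref{lem:taper} to this path.
\end{proof}

We can now construct the two main components.

\begin{lemma}\label{lem:split}
There is a component with $W=0$ and arbitrarily small error, called a splitter, with the following four leads. Two of them, the arms, are mirror images of each other in a horizontal line. The other two, called even and odd, leave on the opposite side. Up to a unimodular factor, a unit wave entering the even or odd lead leaves through the arms with amplitudes $(1,1)/\sqrt2$ or $(1,-1)/\sqrt2$, respectively. The scattering matrix is unitary.
\end{lemma}

\begin{proof}
Take two guides with cross-section $v$ at heights $\pm D$, which bend away from each other symmetrically on one side. The two modes of their common cross-section are even and odd, and have different eigenvalues because the ground state is simple. As $D\to\infty$ they approach the normalised sum and difference of the two translates of $\phi$. Fix a large $D$ and apply Lemma \ref{lem:fan} on the other side.
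\end{proof}

\begin{lemma}\label{lem:cell}
Let $R$ be large, and let $Z$ be the $3R$-neighbourhood of a half-line which starts in $B(0,R)$ and points vertically downwards. Let $p$ be an array of $N$ wells at height at least $6R$, and let $W$ be a load. Then there is a component, called a cell, with the following properties.
\begin{enumerate}
\item It contains the load $W$ and lies in $\{x_d\geq6R-1\}$. It has $N$ leads on each side, directed as in Lemma \ref{lem:fan} and its mirror image.
\item For a suitable basis of modes, its scattering matrix is that of Lemma \ref{lem:load}, up to a unimodular factor on each lead which does not depend on $\kappa$.
\item Its waves vanish on $Z$, and its error is at most $Ce^{-cR}$, with $c$ and $C$ independent of $p$, $N$ and $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach the potential of Lemma \ref{lem:fan} and its mirror image to the two ends of a long piece of the guide $p$. Continue the solutions of \eqref{LS} into the leads, and cut off their decaying remainders at the ends of the straight piece. The error so far can be made as small as we please.

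If the straight piece is long enough, then near $Z$ the waves coincide with the solutions of \eqref{LS}. Multiply them by a cut-off function which vanishes on $Z$ and equals $1$ at distance at least $1$ from $Z$. By \eqref{Psi} and interior estimates, the additional residuals have size at most $CR^de^{-cR}$.
\end{proof}

\section{The interferometer and its properties}\label{sec:int}

Take a cell with $N$ odd, and number the leads on each side from the lowest to the steepest. We draw the following diagram in $\cP$. Its vertices stand for components. Its edges are polygonal lines without crossings, which leave the vertices in the directions of the leads and have a bend at each corner.
\begin{itemize}
\item The cell is at the origin. Small loops join its right leads $1$ and $2$, its left leads $2$ and $3$, its right leads $3$ and $4$, and so on.
\item Two splitters are at $(\mp2,2)$, with their arms facing each other. Their lower arms are joined, within $0\leq x_d\leq2$, to the remaining leads of the cell: the left splitter to the left lead $1$, and the right splitter to the right lead $N$. This forms the \emph{lower branch}.
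\item The \emph{upper branch} is the mirror image of the lower branch in the line $x_d=2$, but with the load omitted.
\item The odd lead of each splitter is a short segment ending in a wall.
\item The \emph{input edge} starts vertically downwards from the origin, passes round on the left, and ends at the even lead of the left splitter. It is not connected to the cell.
\item The \emph{output edge} starts at the even lead of the right splitter and ends in a half-line pointing vertically downwards, to the right of everything else.
\end{itemize}
The edges other than the input and output are called internal.

In this section we study the resulting system of linear equations for the amplitudes. Assign a variable $z_e$ on the unit circle to the input edge and to each internal edge, using the same variable for mirror images. Passage along an edge, in either direction, multiplies an amplitude by $z_e$ and by a fixed unimodular function of $E$. This function accounts for the bends and is the same for mirror images. We write $\Av$ for the mean over the torus of all variables $z=(z_e)$.

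\begin{lemma}\label{lem:av}
Fix $E$, $\kappa$ and a unit vector of amplitudes entering through the input and output edges. For almost every $z$ the equations have a unique solution. The vector $a$ of amplitudes entering the vertices from the internal edges satisfies $\Av\,aa^*\leq1$.
\end{lemma}

\begin{proof}
The equations have the form $a=Xa+Ya^{\rm ext}$. Here $XX^*+YY^*\leq1$, because all scattering matrices are contractions. Multiplying all internal variables by a unimodular number $\zeta$ replaces $X$ by $\zeta X$. So $1-X$ is invertible almost everywhere, and
$$aa^*\leq(1-X)^{-1}(1-XX^*)(1-X^*)^{-1}=\Re\big[(1+X)(1-X)^{-1}\big].$$
The function $\Re[(1+\zeta X)(1-\zeta X)^{-1}]$ is non-negative and harmonic for $|\zeta|<1$, and equals $1$ at $\zeta=0$. Fatou's lemma completes the proof.
\end{proof}

Eliminating the internal amplitudes gives a symmetric contraction
$$\begin{pmatrix}r&t\\ t&r'\end{pmatrix},$$
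where $r$ is the reflection coefficient at the input. Each branch has such a matrix too. Let $t^{(\kappa)}$ be the transmission coefficient of the lower branch. For $\kappa=0$ a wave passes through the modes $1,\dots,N$ in turn, so $|t^{(0)}|=1$. The upper branch has transmission coefficient $t^{(0)}$ for every $\kappa$. Thus for $\kappa=0$ an even wave stays even, and
\begin{equation}\label{transp}
r=r'=0,\qquad|t|=1\qquad\hbox{ if }\kappa=0 .
\end{equation}

The next lemma is the central estimate.

\begin{lemma}\label{lem:phase}
For $\kappa\neq0$ we have $|t^{(\kappa)}-t^{(0)}|\geq c\theta$ on a subset of the torus of measure at least $1/16$. The constant $c>0$ depends only on $d,v$ and $I$.
\end{lemma}

\begin{proof}
Put $e_j=e_j^+$ for odd $j$ and $e_j=e_j^-$ for even $j$. Let $\zeta_j$ be the product of the factors acquired in the first $j-1$ loops, including those from Lemma \ref{lem:cell}(2). Then $\zeta_1=1$, while $\zeta_2,\dots,\zeta_N$ are independent and uniformly distributed. Define
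$$\xi_j=\zeta_jW^{1/2}e_j,\qquad\xi=\sum_j\xi_j,\qquad\mu=\sum_j\norm{\xi_j}^2=\int W\sum_jk_j^{-1}\phi_j^2 .$$
By Lemma \ref{lem:array}, $c\theta\leq\mu\leq C\theta$.

Let $\psi$ be the solution of \eqref{LS} which arises when a wave enters the branch from the left, normalised so that the coefficient of $e_1$ is $1$. Put $g=W^{1/2}\psi$. Applying \eqref{out} successively along the loops, we find that the coefficients of $e_j$ and $\overline{e_j}$ in \eqref{LS} are
$$\zeta_j\Big(1-\frac{i\kappa}2\sum_{l<j}\ip g{\xi_l}\Big)\qquad\hbox{ and }\qquad-\frac{i\kappa}2\,\overline{\zeta_j}\sum_{l>j}\ip g{\overline{\xi_l}},$$
respectively. Consequently,
\begin{equation}\label{Born}
g+\kappa(K_0+K_1)g=\xi,\qquad\frac{t^{(\kappa)}}{t^{(0)}}=1-\frac{i\kappa}2\ip g\xi,
\end{equation}
where
$$K_1=\frac i2\sum_{l<j}\Big(\ip\cdot{\xi_l}\xi_j+\ip\cdot{\overline{\xi_j}}\overline{\xi_l}\Big).$$

The $(l,j)$ term of $K_1$ is $\zeta_j\overline{\zeta_l}$ times a fixed operator. The functions $\zeta_j\overline{\zeta_l}$, $l\neq j$, are orthonormal and have mean zero. Therefore
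$$\Av\norm{K_1}_{HS}^2\leq\mu^2,\qquad\Av\norm\xi^2=\mu,\qquad\Av\norm\xi^4\leq2\mu^2 .$$
By the Paley-Zygmund inequality, $\norm\xi^2\geq\mu/2$ on a set of measure at least $1/8$. By \eqref{K0} and Chebyshev's inequality, $\norm{K_0+K_1}\leq1/4$ outside a set of measure $1/16$, provided $\theta$ is small. Where both estimates hold, \eqref{Born} gives $\norm{g-\xi}\leq\norm\xi/3$, and so $|t^{(\kappa)}-t^{(0)}|\geq\mu/6$.
\end{proof}

\begin{proposition}\label{prop:loss}
There is $c_0>0$, depending only on $d,v$ and $I$, such that for $\kappa\neq0$, $E\in I$ and every complex number $m$ with $|m|\leq1$,
$$\Av\left|\frac t{1-mr}\right|\leq1-2c_0 .$$
\end{proposition}

\begin{proof}
Regard $r$ as a function of the factors $\zeta_-$ and $\zeta_+$ acquired on a round trip to the left and right wall. It is analytic and bounded in the bidisc. The Taylor coefficient of the monomial $\zeta_+$ describes a wave which enters as even, reaches the right splitter as odd, is reflected, and leaves as even. Each of the two conversions has modulus $|t^{(\kappa)}-t^{(0)}|/2$. By Bessel's inequality and Lemma \ref{lem:phase},
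$$\Av|r|^2\geq\frac1{16}\,\Av|t^{(\kappa)}-t^{(0)}|^4\geq c\theta^4 .$$

Next we note that
$$\frac1{2\pi}\int_0^{2\pi}\frac{d\alpha}{|1-\varrho e^{i\alpha}|}=\sum_{n\geq0}\left(\frac{(1/2)_n}{n!}\right)^2\varrho^{2n}\leq\sum_{n\geq0}\frac{(1/4)_n}{n!}\varrho^{2n}=(1-\varrho^2)^{-1/4}$$
for $0\leq\varrho<1$, because $(n+\frac12)^2\leq(n+\frac14)(n+1)$. Let $z_0$ be the variable of the input edge. Then $r$ is proportional to $z_0^2$, while $|t|$ does not depend on $z_0$, and $|t|^2\leq1-|r|^2$. So the mean of $|t/(1-mr)|$ over $z_0$ is at most $(1-|r|^2)^{1/4}\leq1-|r|^2/4$. Averaging over the other variables proves the result.
\end{proof}

\section{Definition of the potentials}

Let $V\geq0$ be bounded and not integrable. One of the $2d$ cones $\{\pm x_j\geq|x|/\sqrt d\}$ carries an infinite integral of $V$. After an orthogonal change of coordinates we may thus assume that
\begin{equation}\label{div}
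\int_{x_d>T}V=\infty\qquad\hbox{ for every }T .
\end{equation}

We shall connect infinitely many interferometers in series. The $n$th one is fed by a guide which runs vertically downwards from a point $o_n$. Let $s_n$ be the coordinate along this guide, measured from $o_n$, and let $e^\pm_{(n)}$ be the corresponding waves $e^\pm$. We define $\sigma_n^\pm$ by \eqref{amp}, with a radius $R_n$ to be chosen.

Given coefficients $r_n,t_n,r_n'$, which are functions of $E$ and $\kappa$, we put $m_1=0$, $B_1=1$ and
\begin{equation}\label{rec}
\begin{gathered}
m_{n+1}=r_n'+\frac{m_nt_n^2}{1-m_nr_n},\qquad\gamma_n=\left|\frac{t_n}{1-m_nr_n}\right|,\\
B_{n+1}=\gamma_n(B_n+2^{-n})+2^{-n}.
\end{gathered}
\end{equation}
The number $m_{n+1}$ is the reflection coefficient at the output when the input is closed by a reflector with coefficient $m_n$. For contractive scattering matrices we therefore have $|m_n|\leq1$ for all $n$.

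\begin{proposition}\label{prop:con}
There are a bounded real $q\in C^\infty(\R^d)$ and a function $W$ with $0\leq W\leq V$, lying in $L^p$ for every $p>1$, such that the following holds with $H_\kappa=-\Delta+q+\kappa W$. For each $n\geq1$ there are a point $o_n$, a radius $R_n\geq\max\{n,4|o_n|\}$, a set $I_n\subseteq I$, a weight $\omega_n\geq0$, and a symmetric contraction with entries $r_n,t_n,r_n'$, vanishing for $E\notin I_n$, with these properties.
\begin{enumerate}
\item In the shell $R_n/2<|x-o_n|<3R_n$ we have $W=0$, and $q=1_{s_n>0}\,v(y)$ is the potential of the vertical guide.
\item $|I\setminus I_n|\leq2^{-n}$ and $\norm{\omega_n}_1+\norm{\omega_n}_\infty\leq2^{-n}$.
\item For $E\in I_n$ and each $\kappa$ there are exponentially decaying $u_n,\widetilde u_n\in H^2$, vanishing on $B(o_n,R_n/2)$, such that
\begin{align*}
(H_\kappa-E)u_n&=\sigma_n^++r_n\sigma_n^--t_n\sigma_{n+1}^++g_n,\\
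(H_\kappa-E)\widetilde u_n&=t_n\sigma_n^--\sigma_{n+1}^--r_n'\sigma_{n+1}^++\widetilde g_n,
\end{align*}
where $\int(|g_n|^2+|\widetilde g_n|^2)/\omega_n\leq4^{-n}$.
\item For $\kappa=0$ and $E\in I_n$ we have $r_n=0$ and $|t_n|=1$. Moreover, setting $u_j=0$ for $E\notin I_j$,
$$\big\|u_n-t_n\big(\chi(s_{n+1})-\chi(s_{n+1}-R_{n+1})\big)e_{(n+1)}^+\big\|_{H^1}+\sum_{j<n}\norm{u_j}_{H^1}\leq R_{n+1}^{1/8}.$$
\item For $\kappa\neq0$ we have $m_nr_n\neq1$ and
$$\int_I\gamma_n(B_n+2^{-n})\,dE\leq(1-c_0)\int_I(B_n+2^{-n})\,dE .$$
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eps_n=\eps_08^{-n}$ with a small constant $\eps_0$. We start from the potential $\chi(s_1)v(y)$ with $o_1=0$. At the beginning of the $n$th step, the potential consists of a part inside $B(o_n,R_n/2)$, which contains all loads chosen so far, and of the vertical lead from $o_n$. The radius $R_n$ is so large that the bound in Lemma \ref{lem:cell}(3) is below $\eps_n/4$. This can be arranged in advance, since that bound does not depend on the array.

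\emph{Choice of the components.} Finitely many translates of the lattice $D_0\mathbb Z^{d-1}$ have unit neighbourhoods which cover $\R^{d-1}$. So by \eqref{div} there are an array with an odd number of wells, at height at least $6R_n$, and a bounded set $\Omega\subset\R\times\bigcup_jB(y_j,1)$ for which $\int_\Omega V$ is as large as we wish. Then $W_n=\theta V1_\Omega/\int_\Omega V$ is a load, and we can ensure that
\begin{equation}\label{Wn}
W_n\leq V,\qquad\norm{W_n}_1=\theta,\qquad\norm{W_n}_\infty\leq2^{-n}\theta .
\end{equation}
Take the cell of Lemma \ref{lem:cell}, with $Z$ the $3R_n$-neighbourhood of the existing lead. Draw the diagram of Section \ref{sec:int} so that the edge lengths $\ell_e$ belonging to the different variables $z_e$ are rationally independent. Choose the splitters, walls and bends so that the errors of all components add up to less than $\eps_n$.

Let $\rho_j$ be the function in \eqref{rho} for the $j$th component. Given $z$, solve the equations of Section \ref{sec:int}, and let $g^j$ be the residual of the resulting wave of that component. Let $\mathcal E(E,z)$ be the sum of $\int|g^j|^2/\rho_j$ over all $j$, the three values of $\kappa$, and the two cases of a unit wave entering at the input or at the output. The amplitudes at a bend have the same moduli as at the ends of its edge. Hence Lemma \ref{lem:av} and \eqref{rho} give $\Av\,\mathcal E\leq C\eps_n$, with an absolute constant $C$.

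Let $\mathcal O$ be the set of $(E,z)$ at which, for all $\kappa$, the equations are uniquely solvable, all amplitudes have modulus less than $M$, and
$$\mathcal E<4^{-n-1},\qquad|1-m_nr|>1/M .$$
For each $E$ this set is open in $z$. If $\eps_0$ is small and $M=M_n$ is large, its complement has measure less than $2^{-n-1}$.

\emph{Assembly.} Dilate the diagram by a large factor $\Lambda$. Leave the cell where it is, place the other components at the vertices and corners, and join them by straight guides. The input edge begins with the existing lead. To align the leads we shift the corners by vectors independent of $\Lambda$, keeping the mirror symmetry. The edges then have lengths $\Lambda\ell_e+\mathrm{const}$. For large $\Lambda$ the potential is unchanged in $B(o_n,3R_n)$.

The waves of the components match along the edges precisely when the equations of Section \ref{sec:int} hold with
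$$z_e=z_e(E)=e^{i\Lambda\ell_ek(E)} .$$
By rational independence and the Riemann-Lebesgue lemma,
$$\int_I\Phi(E,z(E))\,dE\to\int_I\Av\,\Phi(E,\cdot)\,dE\qquad\hbox{ as }\Lambda\to\infty$$
whenever $\Phi$ is a trigonometric polynomial in $z$ with integrable coefficients. By approximation from above, the upper limit of the left hand side is at most the right hand side for every bounded measurable $\Phi$ which is upper semicontinuous in $z$.

We apply this to the indicator function of the complement of $\mathcal O$. We also apply it to $(B_n+2^{-n})\min\{M,|t/(1-m_nr)|\}$, where the minimum is read as $M$ at points where the quotient is undefined. Put $I_n=\{E:(E,z(E))\in\mathcal O\}$, and on $I_n$ let $r_n,t_n,r_n'$ be the coefficients of the assembled network. The output edge changes only the phases of $t_n$ and $r_n'$. For large $\Lambda$ we obtain $|I\setminus I_n|\leq2^{-n}$ and, by Proposition \ref{prop:loss}, property (5). The first part of (4) is \eqref{transp}.

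For $E\in I_n$ glue the waves of the components at the middle of each straight segment. Cut off the wave on the input edge by the factor $\chi(s_n-R_n)$; this produces the terms $\sigma_n^\pm$ in (3). The waves of the cell vanish on $Z$, which contains the old potential. Apart from this, different components are at distances of order $\Lambda$, and their leads diverge. Since the amplitudes are bounded by $M$, the remaining residual equals $\sum_jg^j$, suitably translated, plus a term of size $o(1)$ as $\Lambda\to\infty$. Cutting the waves off on $B(o_n,R_n/2)$ also costs $o(1)$. We fix $\Lambda$ so that these extra terms have size less than $\eps_n$.

\emph{Choice of $R_{n+1}$.} Let $o_{n+1}$ be a point on the final vertical half-line. Choose $R_{n+1}$ so large that $B(o_{n+1},R_{n+1}/2)$ contains $B(o_n,3R_n)$ and everything built so far, except for this half-line. Multiply the two waves by $1-\chi(s_{n+1}-R_{n+1})$. This defines $u_n$ and $\widetilde u_n$, and produces the terms $\sigma_{n+1}^\pm$ up to an exponentially small error.

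Later steps change the potential only outside $B(o_{n+1},3R_{n+1})$, and by at most a fixed constant. The resulting residual is dominated by a constant times the waves restricted to that region, which are exponentially small in $R_{n+1}$. For large $R_{n+1}$ these two further terms have size less than $\eps_n$. The inequality in (4) holds as well, because its left hand side stays bounded as $R_{n+1}\to\infty$.

Let $\omega_n$ be the sum of the translated functions $\rho_j$ and of the functions \eqref{rho} for the extra terms. Properties (2) and (3) follow from the inequality $|\sum g^j|^2/\sum\rho_j\leq\sum|g^j|^2/\rho_j$. This completes the $n$th step.

The potentials stabilise on every bounded set, and we let $q$ be their limit. Put $W=\sum_nW_n$. The loads have disjoint supports, so \eqref{Wn} gives $W\leq V$ and $W\in L^p$ for all $p>1$.
\end{proof}

\section{Spectral properties of the operators}

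We keep the notation of Proposition \ref{prop:con} and write $L=H_0$. Let $\omega_n'=1_{[0,1]}(s_n-R_n)\phi(y)$, in the coordinates of the $n$th vertical guide, so that $|\sigma_n^\pm|\leq C\omega_n'$. The weight
$$\omega=(1+|x|)^{-d-1}+\sum_n\omega_n+\sum_nn^{-2}\omega_n'$$
is bounded and integrable. By the Borel-Cantelli lemma, almost every $E\in I$ lies in $I_n$ for all $n\geq n_0(E)$.

We first show that the unperturbed network is transparent.

\begin{proposition}\label{prop:ac}
$I\subseteq\Sigma(L)$.
\end{proposition}

\begin{proof}
Let $\kappa=0$ and $E\in I_n$ for all $n\geq n_0$. For $n>n_0$ put
$$u=\sum_{j=n_0}^{n-1}\tau_ju_j,\qquad\tau_{n_0}=1,\quad\tau_{j+1}=t_j\tau_j .$$
By Proposition \ref{prop:con}(3) and (4), the sum telescopes to give $(L-E)u=f_n-\tau_n\sigma_n^+$. Here $|\tau_n|=1$ and $f_n=\sigma_{n_0}^++\sum_j\tau_jg_j$, so $\|\omega^{-1/2}f_n\|$ is bounded in $n$.

Put $\eta=R_n^{-1/2}$ and $\vartheta=\exp(-\eta s_n\chi(s_n)/(2k))$. Then
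$$(L-E-i\eta)\vartheta u=\vartheta f_n-\tau_n\vartheta\sigma_n^+-2\vartheta'\partial_{s_n}u-\vartheta''u-i\eta\vartheta u .$$
By Proposition \ref{prop:con}(4), $u$ is the wave $\tau_ne_{(n)}^+$, cut off to $0\leq s_n\leq R_n+1$, plus a term of $H^1$-norm at most $R_n^{1/8}$. For this wave the third and fifth terms on the right cancel in $1\leq s_n\leq R_n$. Also $\vartheta$ is exponentially small in $R_n^{1/2}$ for $s_n\geq R_n$. Thus
$$\norm{(L-E-i\eta)\vartheta u-\vartheta f_n}=O(\eta R_n^{1/8})=o(\eta^{1/2}),\qquad\eta\norm{\vartheta u}^2\to1 .$$
Since $\|(L-E-i\eta)^{-1}\|\leq1/\eta$, we get $\eta^{1/2}\|(L-E-i\eta)^{-1}\vartheta f_n\|\to1$. So $\eta^{1/2}\|(L-E-i\eta)^{-1}\omega^{1/2}\|$ does not tend to zero. By Lemma \ref{lem:bv}(2), almost every such $E$ lies in $\Sigma(L)$.
\end{proof}

\begin{proposition}\label{prop:noac}
The sets $\Sigma(L+W)\cap I$ and $\Sigma(L+iW)\cap I$ have measure zero.
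\end{proposition}

\begin{proof}
Let $A$ be one of the two operators, so that $A^*=H_\kappa$ with $\kappa=1$ or $\kappa=-i$. It suffices to show that $F_f=0$ a.e.\ on $I$ for compactly supported $f\in L^2$.

By \eqref{rec} and Proposition \ref{prop:con}(5), $\int_IB_n\,dE$ decays exponentially. Hence
\begin{equation}\label{Bn}
nB_n(E)\to0\qquad\hbox{ for a.e. }E\in I .
\end{equation}
By Lemma \ref{lem:bv}(1), for a.e.\ $E$ the functions $w_\eta=(H_\kappa-E-i\eta)^{-1}f$ converge in $L^2(\omega\,dx)$ to a solution $w$ of $(H_\kappa-E)w=f$. Fix an $E$ with these two properties which lies in $I_n$ for all large $n$. Constants may now depend on $E$ and $f$. Let $a_n,b_n$ be the amplitudes \eqref{amp} of $w$ defined by $\sigma_n^\pm$. Since $\omega\geq n^{-2}\omega_n'$, we have $|a_n|\leq Cn$.

Let $\vartheta_n$ be the cut-off function of Lemma \ref{lem:flux} for the $n$th shell. For large $n$ it equals $1$ on the support of $f$. As $\Im\kappa\leq0$,
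$$\eta\norm{w_\eta}^2=\Im\ip{w_\eta}f+\Im\kappa\int W|w_\eta|^2\leq\Im\ip{w_\eta}f+\Im\kappa\int\vartheta_nW|w_\eta|^2 .$$
We let $\eta\downarrow0$ and use the equation for $w$. This gives
$$F_f(E)\leq\Im\int\vartheta_n\overline w\,\Delta w=-\Im\int\overline w\,\nabla w\cdot\nabla\vartheta_n .$$
The norm of $w$ on the $n$th shell grows at most polynomially in $R_n$. Put $\Delta_n=a_n-m_nb_n$, so that $|a_n|-|b_n|\leq|\Delta_n|$. Lemma \ref{lem:flux} now yields
\begin{equation}\label{Ff}
F_f(E)\leq|a_n|^2-|b_n|^2+o(1)\leq2|a_n||\Delta_n|+o(1).
\end{equation}

For large $n$ the functions $u_n$ and $\widetilde u_n$ vanish on the support of $f$. Green's formula therefore gives $\int w\,(H_\kappa-E)u_n=\int w\,(H_\kappa-E)\widetilde u_n=0$. By Proposition \ref{prop:con}(3) and the Cauchy-Schwarz inequality, these equations read
$$b_n=r_na_n+t_nb_{n+1}+O(2^{-n}),\qquad a_{n+1}=t_na_n+r_n'b_{n+1}+O(2^{-n}).$$
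Eliminating $a_n$ and $b_n$ and using \eqref{rec}, we find
$$\Delta_{n+1}=\frac{t_n}{1-m_nr_n}\big(\Delta_n+O(2^{-n})\big)+O(2^{-n}).$$
By induction $|\Delta_n|\leq CB_n$ for all large $n$. So \eqref{Bn} and \eqref{Ff} give $F_f(E)=0$, as required.
\end{proof}

Combining the two propositions gives our main result.

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $V\geq0$ be a bounded measurable function on $\R^d$ with $\int V=\infty$, and let $I\subset\R$ be a compact interval. Then there are a bounded real $q\in C^\infty(\R^d)$ and a function $W$ with $0\leq W\leq V$, lying in $L^p(\R^d)$ for every $p>1$, such that the following hold for $L=-\Delta+q$.
\begin{enumerate}
\item The essential support of the a.c.\ spectrum of $L$ contains $I$.
\item The spectrum of $L+W$ is purely singular on $I$.
\item $\Sigma(L+iW)\cap I$ has measure zero. In particular, the characteristic function of $L+iW$ is unitary almost everywhere on $I$.
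\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $v$ by $\mu^2v(\mu\,\cdot)$ with $\mu$ large makes the gap $(\lambda_\circ,\lambda_*)$ longer than $I$. Apply Propositions \ref{prop:con}, \ref{prop:ac} and \ref{prop:noac} to a translate of $I$ inside this gap, and then add a constant to $q$. The last statement follows from Remark \ref{rem:char}.
\end{proof}

\begin{theorem}\label{thm:crit}
Let $d\geq2$ and let $V\geq0$ be bounded and measurable. The following are equivalent, where $L=-\Delta+q$ and $q$ ranges over all bounded real potentials.
\begin{enumerate}
\item $V\in L^1(\R^d)$.
\item For all $q$ and all real $W$ with $|W|\leq V$, the wave operators
$$\mathop{\hbox{\rm s-lim}}_{t\to\pm\infty}e^{it(L+W)}e^{-itL}P_{ac}(L)$$
exist.
\item For all $q$ and all real $W$ with $|W|\leq V$, we have $\sigma_{ac}(L+W)=\sigma_{ac}(L)$.
\item For all $q$ and all $W$ with $0\leq W\leq V$, we have $\Sigma(L+iW)=\Sigma(L)$.
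\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:trace}, (1) implies the other statements. If (1) fails, then Theorem \ref{thm:main} shows that (3) and (4) fail. So does (2), since the existence of either wave operator would make the a.c.\ part of $L$ unitarily equivalent to a part of $L+W$.
\end{proof}

The choice $V=(1+|x|)^{-d}$ proves Yafaev's conjecture.

\begin{corollary}
For every $d\geq2$ there are a smooth bounded real $q$ and a function $W$ with $0\leq W(x)\leq(1+|x|)^{-d}$ such that neither wave operator for the pair $(-\Delta+q+W,-\Delta+q)$ exists, and the two operators have different a.c.\ spectra. This is impossible for any exponent larger than $d$.
\end{corollary}

\section{Discussion}

\subsection{Comparison with the one-dimensional theory}
The equivalence of (1) and (4) in Theorem \ref{thm:crit} is a counterpart of Romanov's theorem \cite{Rom}. On the half-line an escaping wave must visit every point, so any background with a.c.\ spectrum will do. In higher dimensions the background has to be constructed, since for $q=0$ a decay rate $\rho>1$ already preserves the a.c.\ spectrum.

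For real perturbations the contrast with dimension one is sharper. Our $W$ lies in every $L^p$ with $p>1$. Hence the analogue of the $L^2$ conjecture of \cite{KLS} is false for $d\geq2$, and remains false when $L^2$ is replaced by any such $L^p$. The interferometer needs two parallel branches, so the construction gives no information on the conjecture itself.

\subsection{Scope of the construction}
Theorem \ref{thm:crit} characterises pointwise bounds. The perturbation in Theorem \ref{thm:main} is a suitable minorant of $V$, and we make no claim about $L+V$ or $L+iV$ themselves. Also, the a.c.\ spectrum is removed from an arbitrary compact interval, but not from the whole real line. Away from the guides $q$ is constant, and energies above that constant are not controlled by our argument.

\end{document}
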